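\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\def\smallsection#1{\smallskip\noindent\textbf{#1}.}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\WFh}{\operatorname{WF}_h}
\newcommand{\OO}{\mathcal O}
\newcommand{\Pc}{\Psi^{\mathrm{comp}}}

\title[Sharpness of the fractal Weyl bound]
{Resonance projectors and sharpness\\ of the fractal Weyl bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $\delta\in(0,1)$ we construct a smooth surface with funnel ends
whose trapped set is hyperbolic of dimension $2\delta+1$, and whose number of
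resonances in a strip, up to frequency $R$, is comparable to $R^{1+\delta}$.
The fractal Weyl upper bound is therefore attained with a non-integer exponent.
In a geometric sequence of frequency windows we also obtain a band of
resonances between two resonance free strips, with a Weyl asymptotic.
The main tool is a projector which restricts functions to a finite
approximation of a Cantor set.
\end{abstract}

\maketitle

\addtocounter{section}{1}

On a closed Riemannian surface, the number of eigenvalues of the Laplacian
below $R^2$ grows like $R^2$. On a surface of infinite area one counts the set
$\Res$ of scattering resonances instead, and the growth is governed by the
trapped geodesics. Suppose that these form a hyperbolic set of pure dimension
$2\delta+1$ in the unit cotangent bundle. Then for each $\nu>0$ we have the
\emph{fractal Weyl upper bound}
\begin{equation}\label{e:upper}
N(R,\nu):=\#\{\lambda\in\Res\mid 1\leq\Re\lambda\leq R,\ \Im\lambda\geq-\nu\}
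\leq C_\nu R^{1+\delta}.
\end{equation}
Bounds of this type go back to Sj\"ostrand~\cite{Sj}.

The exponent in~\eqref{e:upper} is conjectured to be optimal for large $\nu$,
see~\cite{LSZ,No,Zw17}. A basic question is whether it is attained in even one
scattering problem with non-integer $\delta$. This question is recorded as
open in Dyatlov's paper~\cite{Dy} on normally hyperbolic trapping, where the
exponent is an integer, and we are not aware of any example found since.

We answer it in the affirmative for every $\delta\in(0,1)$, by carrying the
method of resonance projectors of~\cite{Dy} over to a class of fractal trapped
sets. Our surfaces are special. We do not prove the conjecture for general
hyperbolic trapped sets, and in particular not in constant curvature.

\smallsection{Setup}
Let $(X,g)$ be a smooth complete surface which is isometric, outside of a
compact set, to the two ends of a hyperbolic cylinder. With $\Delta_g\geq0$,
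\emph{resonances} are the poles of the meromorphic continuation of
$$
(\Delta_g-\tfrac14-\lambda^2)^{-1}:L^2_{\mathrm{comp}}(X)\to L^2_{\mathrm{loc}}(X)
$$
from $\Im\lambda\gg1$ to $\mathbb C$. They are counted with multiplicity. The
\emph{trapped set} $K\subset S^*X$ is the union of the bounded orbits of the
geodesic flow $\varphi^t$. It has \emph{pure dimension} $2\delta+1$ if the
volume of its $r$-neighborhood is comparable to $r^{2-2\delta}$ as $r\to0$.
If in addition $\varphi^t$ is hyperbolic on $K$, then by
Datchev--Dyatlov~\cite{DD} a disk of fixed radius centered at $R\geq 1$ contains
$\OO(R^\delta)$ resonances. This gives~\eqref{e:upper}.

\smallsection{Distribution of resonances}
Our main result is

\begin{theo}\label{t:main}
For every $\delta\in(0,1)$ there is a $C^\infty$ metric on
$X=\mathbb R\times\mathbb S^1$, equal to that of a hyperbolic cylinder outside
of a compact set, with the following properties. The geodesic flow is hyperbolic
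on $K$, the set $K$ has pure dimension $2\delta+1$, and for each
$\nu\geq1-\delta$ there is $C$ such that for all large $R$,
\begin{equation}\label{e:main}
C^{-1}R^{1+\delta}\leq N(R,\nu)\leq CR^{1+\delta}.
\end{equation}
Moreover, $R^{-1-\delta}N(R,1-\delta)$ has no limit as $R\to\infty$.
\end{theo}

By the last statement, the stronger version of the conjecture, which asks for
an asymptotic $N(R,\nu)\sim C(\nu)R^{1+\delta}$, needs further hypotheses.

The Poincar\'e map of our surfaces is an open baker's map with $q$ branches and
expansion factor $\Lambda=q^{1/\delta}$. The precise assumptions are stated
in~\S\ref{s:dynamics}, and Appendix~\ref{s:example} shows that they can be met.
Under these assumptions we first obtain two resonance free strips:

\begin{theo}\label{t:gaps}
Fix $\delta\in(0,1)$ and $0<\eta<(1-\delta)/4$. Let the assumptions
of~\S\ref{s:dynamics} hold with $\Lambda=q^{1/\delta}$, where $q$ is large
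enough depending on $\delta,\eta$. Then there are $0<\alpha_0<\alpha_1$ such
that for all large integers $k$, each resonance with
$$
\Lambda^{-k}\Re\lambda\in[\alpha_0,\alpha_1],\qquad
\Im\lambda\geq-\tfrac32(1-\delta)+\eta
$$
satisfies $|\Im\lambda+\frac12(1-\delta)|<\eta$.
\end{theo}

We then count the resonances between the strips:

\begin{theo}\label{t:weyl}
Under the assumptions of Theorem~\ref{t:gaps}, for each
$[\alpha_0',\alpha_1']\subset[\alpha_0,\alpha_1]$ we have as $k\to\infty$
\begin{equation}\label{e:weyl}
\begin{gathered}
\#\big\{\lambda\in\Res\mid \Lambda^{-k}\Re\lambda\in[\alpha_0',\alpha_1'],\
|\Im\lambda+\tfrac12(1-\delta)|<\eta\big\}\\
=\frac{\bar\ell}{\pi}\,\big(\alpha_1'-\alpha_0'+o(1)\big)\Lambda^{(1+\delta)k}.
\end{gathered}
\end{equation}
Here $\bar\ell>0$ is the mean return time defined in~\eqref{e:tau}.
\end{theo}

\smallsection{The resonance projector}
The model for the projector of~\cite{Dy} is the restriction
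$f(x',x_n)\mapsto f(x',0)$. On its kernel, waves decay fast by Taylor's formula.
On its image, they decay more slowly and obey a lower bound as well as an upper
bound. The lower bound produces a second resonance free strip, and the argument
principle then gives the Weyl law.

We replace the point $x_n=0$ by the $q^k$ points of the $k$-th generation of a
Cantor set, with $k$ chosen so that their spacing is comparable to the
wavelength. Restriction to these points defines a projector $\Pi$ of rank
$q^k\asymp(\Re\lambda)^\delta$, for which both estimates remain true.
See Proposition~\ref{l:projector}.

\smallsection{Related work}
Fractal upper bounds were proved in various settings by Sj\"ostrand~\cite{Sj},
Zworski~\cite{Zw99}, Guillop\'e--Lin--Zworski~\cite{GLZ},
Sj\"ostrand--Zworski~\cite{SZ07}, Nonnenmacher--Sj\"ostrand--Zworski~\cite{NSZ14},
and Datchev--Dyatlov~\cite{DD}. Matching lower bounds are known for a single
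closed orbit, where $\delta=0$, by G\'erard--Sj\"ostrand~\cite{GS}. For smooth
symplectic trapped sets, Weyl laws in bands are due to Dyatlov~\cite{Dy} and
Faure--Tsujii~\cite{FT}. The lower bounds of Guillop\'e--Zworski~\cite{GZ} and
Jakobson--Naud~\cite{JN10} for hyperbolic surfaces have exponents smaller than
$1+\delta$.

The line $\Im\lambda=-(1-\delta)/2$ corresponds to half of the classical escape
rate. Concentration of resonances near this line was observed numerically
in~\cite{LSZ}. For hyperbolic surfaces it is the conjectured edge of the
essential spectral gap~\cite{JN12}, and the exponent in~\eqref{e:upper} can be
improved above it~\cite{Na,Dy19}.

The closest earlier result is that of Nonnenmacher--Zworski~\cite{NZ}. They
proved a fractal Weyl law for the Walsh quantization of an open baker's map,
an explicitly solvable family of matrices which are not Fourier integral
operators. Our effective Hamiltonian turns out to be a small perturbation of a
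matrix of their type, with extra phases. For the usual quantization of baker's
maps, Dyatlov--Jin~\cite{DJ} singled out alphabets for which a block of the
Fourier matrix is a multiple of a unitary matrix. They proved a gap of size
$(1-\delta)/2$ for these alphabets and observed bands numerically. The same
unitarity condition underlies the spectral Cantor measures of
Jorgensen--Pedersen~\cite{JP}, and it dictates our choice of frequency windows.
Finally, \S\ref{s:grushin} is a version of the reduction to a quantum monodromy
operator of~\cite{SZ02,NSZ11}.

\section{Outline of the paper}

\subsection{Ideas of the proofs}

In suitable coordinates, one passage of a wave through the Poincar\'e section is
described to leading order by an operator of the form
$$
Mu(x)=e^{i\lambda\ell}\Lambda^{-1/2}\sum_{|a|<q/2}e^{iax/\hbar}\,u(a\pm x/\Lambda),
\qquad \ell=\log\Lambda,\quad |\hbar|\asymp(\Re\lambda)^{-1}.
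$$
Resonances occur where $1-M$ is not invertible.

The $k$-th generation of the Cantor set consists of clusters of $q$ points with
spacing $d=\Lambda^{1-k}$. Choose the frequency so that $2\pi|\hbar|\approx qd$.
Then the relevant functions vary on the scale $d$. Each contraction
$x\mapsto a\pm x/\Lambda$ sends a whole cluster to within $\varepsilon d$ of a
single point of the $k$-th generation, where $\varepsilon=q/\Lambda$. Up to a
relative error $\varepsilon$, the values of $Mu$ on a cluster are therefore the
discrete Fourier transform of the values of $u$ at $q$ points.

Thus $M$ acts on the sampled values as $e^{i\lambda\ell}\varepsilon^{1/2}$ times
an almost unitary matrix. On functions vanishing at the sample points, it has
size $|e^{i\lambda\ell}|\varepsilon^{3/2}$. Since
$\varepsilon=e^{-(1-\delta)\ell}$, this explains the depths $\frac12(1-\delta)$
and $\frac32(1-\delta)$. To reach every $\delta<1$ we need constants which do not
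depend on $q$, and we obtain them in a weighted $L^2$ space.

To realize the baker's map exactly by a Riemannian metric, we write the
Poincar\'e map of a hyperbolic cylinder as a product of shears. Each shear can be
changed at will on a small scale by solving an Abel integral equation for the
metric. Three nonlinear shears suffice.

\subsection{Possible improvements}

We use in an essential way that all branches have the same expansion factor.
Otherwise the clusters at a given frequency have many different spacings, and we
do not expect a second resonance free strip. For this reason our argument does
not apply to hyperbolic surfaces, and unlike those of~\cite{Dy} our assumptions
are not stable under perturbations of the metric. It would also be interesting to
count resonances between the windows of Theorem~\ref{t:gaps}.

\subsection{Structure of the paper}
\begin{itemize}
\item \S\ref{s:prelim} lists the results we use from semiclassical analysis.
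\item \S\ref{s:dynamics} states the dynamical assumptions.
\item \S\ref{s:projector} defines $\Pi$ and proves the estimates on its kernel
and image.
\item \S\ref{s:grushin} reduces resonances to an operator on the line.
\item \S\ref{s:weyl} proves Theorems~\ref{t:main}--\ref{t:weyl}.
\item Appendix~\ref{s:example} constructs the surfaces.
\end{itemize}

\section{Semiclassical preliminaries}\label{s:prelim}

We use the notation of~\cite[\S3]{Dy} for wavefront sets $\WFh$ and for the class
$\Pc$ of compactly microlocalized pseudodifferential operators; see
also~\cite{Zw12}. Functions are identified with half-densities. We write
\begin{equation}\label{e:z}
\lambda=h^{-1}+z,\qquad \omega=h\lambda=1+hz,
\end{equation}
where $z$ varies in a fixed compact set, and put $p=|\cdot|_g$ on $T^*X$.

\subsection{Fourier integral operators}\label{s:fio}

Consider a Fourier integral operator associated to a canonical transformation.
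After division by the symplectic half-density, its principal symbol is a section
of the Maslov bundle. We call the operator \emph{flat} on a set if this section is
locally constant and has modulus one there. We need the following standard facts.
\begin{enumerate}
\item[(a)] Products and microlocal inverses of flat operators are flat, and so are
pullbacks of half-densities by diffeomorphisms. An operator associated to the
identity and flat near a compact connected set is microlocally equal there to
$e^{i\vartheta}+hA$, with $\vartheta=\vartheta(h)\in\mathbb R$ and $A\in\Pc$.
\item[(b)] If $P$ has real principal symbol and zero subprincipal symbol, then
$e^{-itP/h}$ is flat.
\item[(c)] Let $P$ be as in~(b). Suppose that a symplectomorphism turns its
principal symbol into the momentum dual to $t$, near the product of a $t$-interval
and a compact contractible set. Then it has a flat quantization $T$ such that
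$PT=T\,hD_t$ microlocally there.
\end{enumerate}
Here (a) is the composition formula for principal symbols. Statement~(b), and~(c)
up to an $\OO(h^2)$ error, follow from the transport equation, which has no term
of order zero; see~\cite[\S25.2]{Ho}. The error in~(c) is removed by conjugating
with operators $1+h^jA_j$, $j\geq1$, whose symbols are found by integration in $t$.

\subsection{Framework near infinity}

Our surfaces are even and asymptotically hyperbolic. The next statement is taken
from~\cite[\S4.4 and Lemmas~4.1, 4.3, 4.4, 4.6]{Dy}, which builds on the work of
Vasy~\cite{Va}. It needs no assumptions on the flow on $K$. Let
$\mathcal U\subset T^*X$ consist of the covectors of length close to $1$ over a
large bounded convex subset of $X$.

\begin{prop}\label{l:framework}
There is a holomorphic family $\mathcal P(\omega):\mathcal H_1\to\mathcal H_2$ of
Fredholm operators of index zero such that resonances are the poles of
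$\mathcal P(\omega)^{-1}$, with multiplicities in the sense of~\cite{GoSi}, and:

1. Microlocally near $\mathcal U$ we have
$\mathcal P(\omega)=B(\omega)(P-\omega)B(\omega)$. Here $B(\omega)\in\Pc$ is
holomorphic in $\omega$ and elliptic near $\mathcal U$, and $P\in\Pc$ is a
self-adjoint microlocal square root of $h^2(\Delta_g-\frac14)$ with principal
symbol $p$.

2. Let $u,f$ have polynomially bounded norms, $\mathcal P(\omega)u=f$, and
$\WFh(f)\subset\mathcal U$. Then the backward trajectory of each point of
$\WFh(u)\cap\mathcal U\cap S^*X$ either meets $\WFh(f)$ or converges to $K$.

3. If in addition $f=\OO(h^\infty)$ and $\WFh(u)\cap K=\emptyset$, then
$u=\OO(h^\infty)_{\mathcal H_1}$.
\end{prop}

Since $h^2\Delta_g$ has zero subprincipal symbol, so does $P$ near $\mathcal U$.

\section{Trapped sets of baker type}\label{s:dynamics}

Let $q\geq3$ be odd and $\Lambda\geq10^4q$. Put
$$
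\ell:=\log\Lambda,\qquad \delta:=\frac{\log q}{\ell},\qquad
\varepsilon:=\frac q\Lambda,\qquad
\mathcal A:=\{a\in\mathbb Z\mid |a|<q/2\}.
$$
Given signs $\sigma_a=\pm1$, $a\in\mathcal A$, define
$$
\gamma_a(x):=a+\sigma_ax/\Lambda,\qquad
\kappa_a(x,\xi):=(\gamma_a^{-1}(x),\gamma_a(\xi)),\qquad
\Omega:=[-4q,4q]^2 .
$$
Note that $\gamma_a([-4q,4q])\subset(a-\frac12,a+\frac12)$.

Let $\boldsymbol\alpha$ be the canonical 1-form on $S^*X$. We assume that there
are two embeddings $\iota_\pm$ of a neighborhood of $\Omega$ into $S^*X$,
transverse to the flow, such that with $\Sigma_\pm:=\iota_\pm(\Omega)$:
\begin{enumerate}
\item\label{a:form} $\iota_\pm^*\boldsymbol\alpha=c\,\xi\,dx$ for a constant
$c\neq0$;
\item\label{a:section} each trajectory in $K$ meets $\Sigma_+\cup\Sigma_-$
infinitely often in both time directions, and no trajectory in $S^*X$ meets both
$\Sigma_+$ and $\Sigma_-$;
\item\label{a:return} for $\rho\in\Omega$, the trajectory of $\iota_\pm(\rho)$
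meets $\Sigma_\pm$ at a positive time if and only if $\kappa_a(\rho)\in\Omega$ for
some $a$. In that case the first return is at $\iota_\pm(\kappa_a(\rho))$, and the
return time $\tau$ satisfies $|\tau-\ell|\leq\varepsilon$.
\end{enumerate}

It follows that $K\cap\Sigma_\pm=\iota_\pm(\mathcal C\times\mathcal C)$, where
$\mathcal C=\bigcup_a\gamma_a(\mathcal C)\subset(-q/2,q/2)$ is a self-similar
Cantor set of dimension $\delta$. Hence $K$ has pure dimension $2\delta+1$.
The flow is hyperbolic on $K$, because
$d\kappa_a=\sigma_a\operatorname{diag}(\Lambda,\Lambda^{-1})$.

If $(x',\xi')=\kappa_a(x,\xi)$, then
$d\tau=c(\xi'\,dx'-\xi\,dx)=ca\,dx'$. So the return time on the branch $a$ is an
affine function of $x'$. We write
\begin{equation}\label{e:tau}
\tau=\tau_a^\pm(x')=\ell_a^\pm+cax',\qquad
\bar\ell:=\frac1{2q}\sum_{\pm}\sum_{a\in\mathcal A}\ell_a^\pm .
\end{equation}

\section{The projector $\Pi$}\label{s:projector}

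In this section $C$ and the constants in $\OO(\cdot)$ are independent of
$q,\Lambda,k$, unless stated otherwise.

\subsection{Construction of $\Pi$}

For a word $w=w_1\dots w_j\in\mathcal A^j$, put
$x_w:=\gamma_{w_1}\circ\dots\circ\gamma_{w_j}(0)$ and
$\sigma_w:=\sigma_{w_1}\cdots\sigma_{w_j}$. Then $|x_w|<q/2$, and the points
$x_w$, $w\in\mathcal A^j$, are $\Lambda^{1-j}$-separated. Fix $k\geq2$ and put
$d:=\Lambda^{1-k}$. For $w\in\mathcal A^{k-1}$ and $a,b\in\mathcal A$ we have
\begin{equation}\label{e:words}
x_{aw}=\gamma_a(x_w),\qquad x_{wb}=x_w+\sigma_wbd .
\end{equation}
Define the weight and the norms
$$
m(x):=\sum_{w\in\mathcal A^{k-1}}\Big\langle\frac{x-x_w}{qd}\Big\rangle^{-4},
\qquad
\|u\|_j^2:=\sum_{i=0}^j\int_{\mathbb R}m\,|(d\cdot\partial_x)^iu|^2 .
$$
Let $\mathcal W$ be the Hilbert space with the norm $\|\cdot\|_2$. We have
\begin{equation}\label{e:temperate}
C^{-1}d^4\langle x\rangle^{-4}\leq m(x)\leq C,\qquad
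m(x)\leq C\Big\langle\frac{x-y}{qd}\Big\rangle^4m(y).
\end{equation}
The intervals $J_w:=(x_w-d/2,x_w+d/2)$, $w\in\mathcal A^k$, are disjoint, and
$m\geq C^{-1}$ on them. By Sobolev's inequality,
\begin{equation}\label{e:sobolev}
\sum_{w\in\mathcal A^k}d\,\sup_{J_w}\big(|u|^2+d^2|u'|^2\big)\leq C\|u\|_2^2 .
\end{equation}

Fix $\chi_0\in C_0^\infty(-\frac12,\frac12)$ equal to $1$ on
$[-\frac14,\frac14]$. Define $S:\mathcal W\to\mathbb C^{\mathcal A^k}$ and
$I:\mathbb C^{\mathcal A^k}\to\mathcal W$ by
$$
(Su)_w:=d^{1/2}u(x_w),\qquad
Iv(x):=d^{-1/2}\sum_{w\in\mathcal A^k}v_w\,\chi_0\Big(\frac{x-x_w}d\Big).
$$
With the Euclidean norm $|\cdot|$ on $\mathbb C^{\mathcal A^k}$, we have
$\|S\|,\|I\|\leq C$ and $SI=1$. Therefore
$$
\Pi:=IS
$$
is a projector of rank $q^k$ whose kernel is $\ker S$.

Now let $\hbar$ be a nonzero real number such that
\begin{equation}\label{e:window}
\Big|\frac{qd}{2\pi|\hbar|}-1\Big|\leq\Lambda^{-2}.
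\end{equation}
Fix $\chi\in C_0^\infty((-2,2);[0,1])$ equal to $1$ on $[-1,1]$. For smooth
functions $\beta_a$ supported in $[-2q,2q]$, put
\begin{equation}\label{e:model}
U_au(x):=\Lambda^{-1/2}e^{iax/\hbar}u(\gamma_a(x)),\quad
\mathcal L:=\sum_{a\in\mathcal A}\beta_aU_a,\quad
M_0:=\chi(\hbar D_x/q)\mathcal L .
\end{equation}
Define matrices $\mathcal F,\mathcal D$ on $\mathbb C^{\mathcal A^k}$ as follows:
for $w\in\mathcal A^{k-1}$,
$$
(\mathcal Fv)_{wb}:=q^{-1/2}\sum_{a\in\mathcal A}
e^{2\pi i(\sgn\hbar)\sigma_wab/q}\,v_{aw},\qquad
(\mathcal Dv)_{aw}:=\beta_a(x_w)e^{iax_w/\hbar}v_{aw}.
$$
The matrix $\mathcal F$ is unitary, since $\mathcal A$ is a complete set of
residues modulo $q$.

\begin{prop}\label{l:projector}
Assume~\eqref{e:window}. Let $\sup|\beta_a|\leq2$, and let the $\beta_a$ lie in a
bounded subset of $C^\infty$. Then for $k$ large enough depending on this subset
and on $q,\Lambda$,
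\begin{gather}
\label{e:kernel}
\|M_0\|_{\mathcal W\to\mathcal W}\leq C\varepsilon^{1/2},\qquad
\|M_0(1-\Pi)\|_{\mathcal W\to\mathcal W}\leq C\varepsilon^{3/2},\\
\label{e:image}
\|SM_0I-\varepsilon^{1/2}\mathcal F\mathcal D\|\leq C\varepsilon^{3/2}.
\end{gather}
\end{prop}

\subsection{Estimate on the kernel of $\Pi$}

By~\eqref{e:window}, $\chi(\hbar D_x/q)$ is the convolution with a Schwartz
function rescaled to length $\asymp d$. By~\eqref{e:temperate} and Young's
inequality, $\|\chi(\hbar D_x/q)u\|_2\leq C\|u\|_0$. So~\eqref{e:kernel} follows
from

\begin{lemm}\label{l:taylor}
We have $\|\mathcal Lu\|_0\leq C\varepsilon^{1/2}|Su|+C\varepsilon^{3/2}\|u\|_2$.
\end{lemm}

\begin{proof}
Let $J$ be an interval of length $2\pi|\hbar|\asymp qd$. The functions
$e^{iax/\hbar}$ are orthogonal on $J$. For
$G(x,y):=\sum_ae^{iax/\hbar}v_a(y)$ and $x\in J$ we have
$$
|G(x,x)|^2\leq2\int_J\big(|J|^{-1}|G(x,y)|^2+|J|\,|\partial_yG(x,y)|^2\big)\,dy .
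$$
Integration in $x$ gives
$$
\int_J\Big|\sum_ae^{iax/\hbar}v_a(x)\Big|^2dx
\leq2\sum_a\int_J\big(|v_a|^2+|J|^2|v_a'|^2\big).
$$
We apply this to $v_a=\Lambda^{-1/2}\beta_a\cdot(u\circ\gamma_a)$, taking $k$ so
large that $|J|\sup|\beta_a'|\leq1$. The weight $m$ varies by a bounded factor on
$J$. Summing over a partition of $\mathbb R$ into such intervals and changing
variables, we get
\begin{equation}\label{e:pushed}
\|\mathcal Lu\|_0^2\leq C\int\widetilde m\,\big(|u|^2+\varepsilon^2d^2|u'|^2\big),
\end{equation}
where by~\eqref{e:words}
$$
\widetilde m(x):=\sum_am(\gamma_a^{-1}(x))
=\sum_{w\in\mathcal A^k}\Big\langle\frac{x-x_w}{\varepsilon d}\Big\rangle^{-4}.
$$

We split the term of index $w$ into the parts $x\notin J_w$ and $x\in J_w$. For
$x\notin J_w$, this term is at most
$C\varepsilon^4\langle(x-x_w)/d\rangle^{-4}$. Moreover, for
$w'\in\mathcal A^{k-1}$,
\begin{equation}\label{e:cluster}
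\sum_{b\in\mathcal A}\Big\langle\frac{x-x_{w'b}}d\Big\rangle^{-4}
\leq C\Big\langle\frac{x-x_{w'}}{qd}\Big\rangle^{-4}.
\end{equation}
Indeed, the left-hand side is always bounded, and for $|x-x_{w'}|\geq qd$ it is at
most $16qd^4|x-x_{w'}|^{-4}$. So the parts $x\notin J_w$ contribute at most
$C\varepsilon^4\|u\|_1^2$ to~\eqref{e:pushed}.

On $J_w$ we use $|u(x)|\leq|u(x_w)|+|x-x_w|\sup_{J_w}|u'|$. The corresponding
part is then at most
$$
C\varepsilon d\,|u(x_w)|^2+C(\varepsilon d)^3\sup_{J_w}|u'|^2 .
$$
We sum over $w$ and use~\eqref{e:sobolev}.
\end{proof}

We also record a rough bound, with constants that may depend on $q,\Lambda$.
By~\eqref{e:cluster} we have $\widetilde m\leq Cm$, so each $U_a$ is bounded for the norm
$\|\cdot\|_0$. Let $h\asymp d$ and let $A\in\Pc(\mathbb R)$ be compactly
supported. The kernels of $(h\partial_x)^jA$ are
$\OO(h^{-1}\langle(x-y)/h\rangle^{-\infty})$, so~\eqref{e:temperate} gives
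\begin{equation}\label{e:rough}
\|Au\|_2+\|AU_au\|_2\leq C\|u\|_0\quad\text{uniformly in }k .
\end{equation}

\subsection{Estimate on the image of $\Pi$}

We now prove~\eqref{e:image}. Let $w\in\mathcal A^{k-1}$. By~\eqref{e:words} we
have $|\gamma_a(x_{wb})-x_{aw}|\leq\varepsilon d/2$, and so
$Iv(\gamma_a(x_{wb}))=d^{-1/2}v_{aw}$. Hence
$$
(S\mathcal LIv)_{wb}=\varepsilon^{1/2}q^{-1/2}\sum_{a}
e^{i\sigma_wabd/\hbar}\,\beta_a(x_{wb})\,e^{iax_w/\hbar}\,v_{aw}.
$$
Replace $d/\hbar$ by $2\pi(\sgn\hbar)/q$ in the first exponential, and
$\beta_a(x_{wb})$ by $\beta_a(x_w)$. By~\eqref{e:window}, for large $k$ this
changes each coefficient in the sum by $\OO(q\Lambda^{-2})$. The matrix consists
of $q\times q$ blocks indexed by $w$, and $q^{3/2}\Lambda^{-2}\leq\varepsilon$.
Therefore
$$
\|S\mathcal LI-\varepsilon^{1/2}\mathcal F\mathcal D\|\leq C\varepsilon^{3/2}.
$$

It remains to estimate $S(1-\chi(\hbar D_x/q))\mathcal LI$. Write
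$\beta_aU_aIv=e^{iax/\hbar}v_a$. For large $k$ we have
$\|(d\cdot\partial_x)^3v_a\|_{L^2}\leq C\Lambda^{-3}|v|$. Since $|a|<q/2$, the
multiplier $1-\chi((\hbar D_x+a)/q)$ is supported at frequencies of absolute value
at least $q/(2|\hbar|)\geq1/d$. By Plancherel's theorem, the function
$u_a:=(1-\chi(\hbar D_x/q))\beta_aU_aIv$ satisfies
$$
|Su_a|\leq C\big(\|u_a\|_{L^2}+d\,\|u_a'\|_{L^2}\big)\leq C\Lambda^{-3}|v| .
$$
The sum over $a$ is at most $Cq\Lambda^{-3}|v|\leq C\varepsilon^{3/2}|v|$. This
completes the proof of Proposition~\ref{l:projector}.

\section{Grushin problem}\label{s:grushin}

We now fix a surface satisfying the assumptions of~\S\ref{s:dynamics}. In this
section constants may depend on the surface and on the compact set containing
$z$. Put
\begin{equation}\label{e:alpha}
\alpha_0:=\frac{2\pi(1-\Lambda^{-2})}{q|c|\Lambda},\qquad
\alpha_1:=\frac{2\pi(1+\Lambda^{-2})}{q|c|\Lambda},\qquad \hbar:=\frac hc .
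\end{equation}
We assume that $h^{-1}\in\Lambda^k[\alpha_0,\alpha_1]$, which is the same
as~\eqref{e:window}. Each object below has two copies, one for each of
$\Sigma_\pm$. They do not interact, by assumption~\eqref{a:section}. We suppress
the index $\pm$ and work on $\mathcal W^2=\mathcal W\oplus\mathcal W$.

The map $(t,x,\xi,E)\mapsto E\cdot\varphi^t(\iota(x,\xi))\in T^*X$ is an embedding
for $|t|\leq1$, $(x,\xi)\in\Omega$, $E>0$. It pulls the canonical 1-form back to
$E\,dt+cE\xi\,dx$. So $(t,x;E,cE\xi)$ are symplectic coordinates in which $p=E$.
By~\S\ref{s:fio}(c), they have a flat quantization $T$, with a microlocal inverse
$T'$, such that $PT=T\,hD_t$ microlocally near the box
$\{|t|\leq1,\ (x,\xi)\in\Omega,\ E=1\}$. We take $T,T'$ compactly supported and
compactly microlocalized, and label the point $(x,c\xi)\in T^*\mathbb R$ by
$(x,\xi)$.

Put $\mathcal X:=\chi(\hbar D_x/q)\chi(x/q)$. Take a compactly supported
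$\widetilde{\mathcal X}\in\Pc(\mathbb R)$ which is microlocally equal to $1$ near
$[-2q,2q]^2$ and has wavefront set in $\Omega':=[-3q,3q]^2$. Take
$\psi_0\in C_0^\infty(-0.6,-0.4)$ and $\psi_1\in C_0^\infty(-0.1,0.1)$, each of
integral $1$. Define
\begin{align*}
R_+&:\mathcal H_1\to\mathcal W^2,&
R_+u&:=\mathcal X\int\psi_0(t)e^{-i\lambda t}(T'B(\omega)u)(t,\cdot)\,dt,\\
R_-&:\mathcal W^2\to\mathcal H_2,&
R_-f&:=-ihB(\omega)T\big(\psi_1(t)e^{i\lambda t}\widetilde{\mathcal X}f\big).
\end{align*}
These are trace class operators, holomorphic in $z$, and their norms are
polynomially bounded in $h$ by~\eqref{e:temperate}. The first one reads off a wave
just before the section, and the second one emits a wave at the section.

\begin{lemm}\label{l:monodromy}
There are real numbers $\vartheta_a=\vartheta_a(h)$ with the following property.
Define $M_0(z)$ by~\eqref{e:model} with
\begin{equation}\label{e:beta}
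\beta_a(x)=e^{i\vartheta_a}\chi(x/q)e^{iz\tau_a(x)} .
\end{equation}
Then there is an operator $M=M_0\widetilde{\mathcal X}+\OO(h)$ on $\mathcal W^2$
such that for all $u,f$ with polynomially bounded norms,
$$
\mathcal P(\omega)u=R_-f\quad\Longrightarrow\quad
R_+u=M(R_+u+f)+\OO(h^\infty)_{\mathcal W^2}.
$$
\end{lemm}

\begin{proof}
Put $\tilde u:=B(\omega)u$ and $v:=\int\psi_0e^{-i\lambda t}T'\tilde u\,dt$, so
that $R_+u=\mathcal Xv$. By part~1 of Proposition~\ref{l:framework},
$(hD_t-\omega)T'\tilde u=-ih\psi_1e^{i\lambda t}\widetilde{\mathcal X}f$
microlocally in the box. Integrating in $t$, we find there
\begin{equation}\label{e:box}
T'\tilde u=e^{i\lambda t}\Big(v+\Big(\int_{-\infty}^t\psi_1\Big)
\widetilde{\mathcal X}f\Big)+\OO(h^\infty).
\end{equation}

We first locate $\WFh(v)$. Let $\rho'\in\WFh(v)$ be an interior point of $\Omega$.
By~\eqref{e:box}, $\varphi^{-1/2}(\iota(\rho'))\in\WFh(u)$. By part~2 of
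Proposition~\ref{l:framework}, the backward trajectory of this point meets
$\WFh(R_-f)$ or converges to $K$. In both cases the trajectory of $\iota(\rho')$
meets $\iota(\Omega')$ at a negative time. By assumption~\eqref{a:return}, any
intermediate returns lie in $[-q/2,q/2]^2$. Hence
\begin{equation}\label{e:wf}
\WFh(v)\cap\operatorname{int}\Omega\ \subset\ \bigcup_a\kappa_a(\Omega')
\ \subset\ \{|\xi|<q/2\}.
\end{equation}
The sets $\kappa_a(\Omega')$ are pairwise disjoint.

Next we follow one branch. Put $\ell':=\ell-1$ and consider the connected set
$$
Q_a:=\{t'\in[-0.6,-0.4],\ (x',\xi')\in\kappa_a(\Omega')\cap[-2q,2q]^2,\ E=1\}.
$$
By~\eqref{e:tau}, near $Q_a$ the map $e^{-\ell'H_p}$ is the cotangent lift of the
affine map
$$
(t',x')\mapsto(t,x)=(t'-\ell'+\tau_a(x'),\ \gamma_a(x')),
$$
and $t\in[0.3,0.7]$ there. The backward trajectories of length $\ell'$ from $Q_a$
miss $\WFh(R_-f)$, since $\tau_a$ is the first return time. By Duhamel's formula,
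$\tilde u=e^{i\lambda\ell'}e^{-i\ell'P/h}\tilde u+\OO(h^\infty)$ microlocally near
$Q_a$. By~\S\ref{s:fio}(a),(b), the operator $T'e^{-i\ell'P/h}T$ is there the
pullback of half-densities by this affine map, followed by $e^{i\vartheta}+hA$
for some $\vartheta\in\mathbb R$, $A\in\Pc(\mathbb R^2)$.

We insert~\eqref{e:box} on both sides and integrate against
$\psi_0(t')e^{-i\lambda t'}$. Since
$e^{i\lambda\tau_a(x)}=e^{i\ell_a/h}e^{iax/\hbar}e^{iz\tau_a(x)}$, we get,
microlocally near $\kappa_a(\Omega')\cap[-2q,2q]^2$,
\begin{equation}\label{e:branch}
v=\mathcal M_a(v+\widetilde{\mathcal X}f)+\OO(h^\infty),\qquad
\mathcal M_a:=\big(e^{i\vartheta_a}e^{iz\tau_a}+hA_a(z)\big)U_a .
\end{equation}
Here $\vartheta_a=\vartheta+\ell_a/h$, and $A_a(z)$ is a bounded family of
compactly supported operators in $\Pc(\mathbb R)$, independent of $u,f$.

The right-hand side of~\eqref{e:branch} uses $v$ only near
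$\Omega'\cap\{|x|\leq q/2\}$. By~\eqref{e:wf}, on this set
$v=\widetilde{\mathcal X}\mathcal Xv+\OO(h^\infty)$. At points of $[-2q,2q]^2$
outside $\bigcup_a\kappa_a(\Omega')$, both $v$ and the ranges of all
$\mathcal M_a\widetilde{\mathcal X}$ are microlocally trivial. We conclude that
$$
\mathcal Xv=M(\mathcal Xv+f)+\OO(h^\infty),\qquad
M:=\mathcal X\sum_a\mathcal M_a\widetilde{\mathcal X},
$$
with the remainder in the Schwartz class. Finally,
$M=M_0\widetilde{\mathcal X}+\OO(h)$ by~\eqref{e:rough}.
\end{proof}

\begin{prop}\label{l:grushin}
For large $k$ there is a holomorphic family of trace class operators
$\widetilde M(z)=M_0(z)+\OO(h)_{\mathcal W^2\to\mathcal W^2}$ such that the
resonances $h^{-1}+z$ are given, with multiplicities, by the zeros of
$\det(1-\widetilde M(z))$.
\end{prop}

\begin{proof}
The operator $\mathcal P_0:=\mathcal P(\omega)+R_-R_+$ has index zero. Suppose that
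$\mathcal P_0u=R_-f$, with $u,f$ polynomially bounded. Then
$\mathcal P(\omega)u=R_-(f-R_+u)$, and Lemma~\ref{l:monodromy} gives
\begin{equation}\label{e:effective}
R_+u=Mf+\OO(h^\infty).
\end{equation}

We claim that $\mathcal P_0u=R_-f$ implies $\|u\|\leq h^{-n}\|f\|$, for some fixed
$n$ and all small $h$. Otherwise there are solutions along a sequence $h\to0$ with
$\|u\|=1$ and $f=\OO(h^\infty)$. By~\eqref{e:effective}, $R_+u$ is
$\OO(h^\infty)$, and hence so is $\mathcal P(\omega)u$. By~\eqref{e:box},
$\WFh(u)$ misses $\iota(\mathcal C\times\mathcal C)$. By propagation of
singularities, it misses $K$. This contradicts part~3 of
Proposition~\ref{l:framework}.

In particular, $\mathcal P_0$ is injective and thus invertible.
By~\eqref{e:effective}, the holomorphic family
$\mathcal E:=R_+\mathcal P_0^{-1}R_-$ is equal to $M+\OO(h^\infty)$. Since
$\mathcal P(\omega)=(1-R_-R_+\mathcal P_0^{-1})\mathcal P_0$, the resonances are the zeros
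of $\det(1-\mathcal E)$, with multiplicities~\cite{GoSi}.

It remains to remove the cutoff $\widetilde{\mathcal X}$. Put
$Z:=M_0(1-\widetilde{\mathcal X})$. Since
$(1-\widetilde{\mathcal X})\mathcal X=\OO(h^\infty)$, both $Z^2$ and $Z\mathcal E$
are $\OO(h^\infty)$. So $1-Z$ is invertible, and we can take
$$
\widetilde M:=1-(1-Z)(1-\mathcal E)=\mathcal E+Z+\OO(h^\infty)=M_0+\OO(h).\qedhere
$$
\end{proof}

\section{Weyl law for resonances}\label{s:weyl}

Let $\delta,\eta$ be as in Theorem~\ref{t:gaps} and $\alpha_0,\alpha_1$ as
in~\eqref{e:alpha}. Put $y_0:=-(1-\delta)/2$. Fix $L\geq1$ and consider $z$ in the
rectangle
\begin{equation}\label{e:rectangle}
-1\leq\Re z\leq L+1,\qquad 3y_0+\eta\leq\Im z\leq1 .
\end{equation}
All statements below hold for $k$ large enough depending on $L$ and the surface,
uniformly in $h^{-1}\in\Lambda^k[\alpha_0,\alpha_1]$. Define
$$
\varrho(z):=\varepsilon^{1/2}e^{-\ell\Im z}=e^{-\ell(\Im z-y_0)} .
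$$
In~\eqref{e:rectangle} we have $\varepsilon\varrho\leq e^{-\eta\ell}$.

\begin{proof}[Proof of Theorem~\ref{t:gaps}]
Take $\beta_a$ from~\eqref{e:beta}. Since $|\tau_a-\ell|\leq\varepsilon$, the
functions $e^{\ell\Im z}\beta_a$ are bounded by $2$ and have modulus
$1+\OO(\varepsilon)$ on $[-q,q]$. Propositions~\ref{l:projector}
and~\ref{l:grushin} give, with $C$ independent of $q,\Lambda,L$,
$$
\|\widetilde M\|\leq C\varrho,\qquad
\|\widetilde M(1-\Pi)\|\leq C\varepsilon\varrho,\qquad
\|S\widetilde MI-\varrho V\|\leq C\varepsilon\varrho .
$$
Here $V=V(\Re z)$ is the unitary matrix of size $2q^k$ whose two blocks are
$\mathcal F$ times the diagonal matrices with entries
$$
\exp i\big(\vartheta_a^\pm+ax_w/\hbar+\tau_a^\pm(x_w)\Re z\big),\qquad
a\in\mathcal A,\ w\in\mathcal A^{k-1}.
$$
Since $\sum_{a\in\mathcal A}a=0$, formula~\eqref{e:tau} gives
\begin{equation}\label{e:winding}
\det V(\Re z)=\det V(0)\,\exp(2iq^k\bar\ell\Re z).
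\end{equation}

Put $Y:=\widetilde M(1-\Pi)$. For $q$ large depending on $\delta,\eta$, both
$\varepsilon$ and $e^{-\eta\ell}$ are small, and $\|Y\|\leq1/2$. Then
$1-\widetilde M=(1-Y)(1-(1-Y)^{-1}\widetilde MIS)$. So the resonances are, with
multiplicities, the zeros of
$$
F(z):=\det(1-H(z)),\qquad H:=S(1-Y)^{-1}\widetilde MI .
$$
The matrix $H(z)$ is holomorphic, has size $2q^k$, and for large $q$ satisfies
\begin{equation}\label{e:almost-unitary}
\|\varrho^{-1}H-V\|\leq C(\varepsilon+\varepsilon\varrho)\leq\tfrac12 .
\end{equation}
Its singular values therefore lie in $[\varrho/2,3\varrho/2]$. We may assume that
$e^{\eta\ell}\geq4$, and then
\begin{equation}\label{e:two-sided}
\|H\|\leq\tfrac12\ \text{ for }\Im z\geq y_0+\eta,\qquad
\|H^{-1}\|\leq\tfrac12\ \text{ for }\Im z\leq y_0-\eta .
\end{equation}
So $F$ has no zeros in these two regions. There are no resonances with
$\Re\lambda>0$ and $\Im\lambda>0$, and the theorem follows by taking $\Re z=0$.
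\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:weyl}]
We apply the argument principle to $F$ on $[0,L]+i[y_0-\eta,y_0+\eta]$. The
constants in $\OO(q^k)$ below do not depend on $L$.

If $A$ is a matrix of size $2q^k$ and $\|A\|\leq1/2$, then $\arg\det(1+A)$ has a
continuous branch which is $\OO(q^k)$. By~\eqref{e:two-sided}, the change of
$\arg F$ along the top side is therefore $\OO(q^k)$. On the bottom side we write
$$
F=\det(-\varrho V)\,\det(\varrho^{-1}V^{-1}H)\,\det(1-H^{-1}).
$$
By~\eqref{e:winding}--\eqref{e:two-sided}, the change of $\arg F$ from left to
right is $2q^k\bar\ell L+\OO(q^k)$.

Let $z_0$ be a point of the line $\Im z=y_0+\eta$ at or near a top corner. The
disk $\{|z-z_0|\leq3\eta\}$ lies in~\eqref{e:rectangle}. On it we have
$\log|F|\leq Cq^k$, while $\log|F(z_0)|\geq-Cq^k$. By Jensen's formula, $F$ has
$\OO(q^k)$ zeros in $\{|z-z_0|\leq5\eta/2\}$, and $\arg F$ changes by $\OO(q^k)$
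along each zero free segment of length $2\eta$ starting at $z_0$;
see~\cite[\S9.4]{Ti}. We move the vertical sides slightly if they contain zeros.

It follows that the number of resonances in the band with
$h^{-1}\leq\Re\lambda<h^{-1}+L$ is
$$
\pi^{-1}\bar\ell Lq^k+\OO(q^k).
$$
We add these up for $h^{-1}=\alpha_0'\Lambda^k+jL$, $j=0,1,\dots$. The left-hand
side of~\eqref{e:weyl} is then equal to
$$
\big(\pi^{-1}\bar\ell+\OO(L^{-1})\big)(\alpha_1'-\alpha_0')\Lambda^kq^k+\OO(Lq^k).
$$
Since $q=\Lambda^\delta$, it remains to let $k\to\infty$ and then $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Take $\eta=(1-\delta)/5$, a large odd $q$, and $\Lambda=q^{1/\delta}$. Let $(X,g)$
be the surface of Proposition~\ref{l:example}. The properties of $K$ were checked
in~\S\ref{s:dynamics}, and the upper bound in~\eqref{e:main} is~\eqref{e:upper}.
For the lower bound, apply Theorem~\ref{t:weyl} with $k$ such that
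$\alpha_1\Lambda^k\leq R<\alpha_1\Lambda^{k+1}$.

Suppose that $R^{-1-\delta}N(R,1-\delta)$ had a limit $C_0$.
Theorems~\ref{t:gaps} and~\ref{t:weyl} would then give
$C_0(\alpha^{1+\delta}-\alpha_0^{1+\delta})=\pi^{-1}\bar\ell(\alpha-\alpha_0)$ for
all $\alpha\in[\alpha_0,\alpha_1]$. This is impossible, as $\delta,\bar\ell>0$.
\end{proof}

\appendix
\section{Surfaces with trapping of baker type}\label{s:example}

\begin{prop}\label{l:example}
Let $q\geq3$ be odd and $\Lambda=e^\ell\geq10^4q$. Let the signs $\sigma_a$
alternate, with $\sigma_a=1$ for $a=\pm(q-1)/2$. Then the hyperbolic cylinder with
closed geodesic of length $\ell$ has a smooth compactly supported perturbation
which satisfies the assumptions of~\S\ref{s:dynamics}.
\end{prop}

Choose an integer $n\geq2$ such that $s:=\Lambda^{1/n}\in[2,4]$, and put
$\mu:=\sqrt s$ and $\mathsf t:=\mu+\mu^{-1}>2$.

\subsection{A three term recurrence}\label{s:recurrence}

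Put $m_a:=\sigma_as$. Choose smooth functions $\psi,\phi$ on $\mathbb R$ such that
$\psi(t)=\mu t$ and $\phi(t)=(s-1)t$ for $|t|\geq q$, and
$$
\psi'(t)=(\mu-\mu^{-1})\frac{m_a}{m_a-1},\qquad \phi(t)=(m_a-1)(t-a)
\qquad\text{for }|t-a|\leq\tfrac14,\ a\in\mathcal A .
$$
The prescribed slopes of $\psi$ lie in $[\mu/3,\mu]$, so we can arrange that
$\psi'\geq\mu/3$ everywhere. By the choice of the signs $\sigma_a$, we can arrange
that $|\phi|\geq1/4$ outside of these $q$ intervals. Define $F_j$, periodic in $j$
with period $2n$, by
$$
F_1(y)=F_3(y)=\psi(y)+y/\mu,\quad F_2(\psi(t))=2t+\phi(t),\quad
F_j(y)=\mathsf ty\quad(4\leq j\leq2n).
$$
Then $F_j(y)=\mathsf ty$ for all $j$ when $|y|\geq2q$. Consider the recurrence
\begin{equation}\label{e:recurrence}
y_{j+1}+y_{j-1}=F_j(y_j).
\end{equation}
We parametrize its solutions by $(x,\xi)$, where
\begin{equation}\label{e:coordinates}
y_0=x/\mu+\mu s\xi/\Lambda,\qquad y_1=x+s\xi/\Lambda .
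\end{equation}
Let $(x',\xi')$ correspond in the same way to $(y_{2n},y_{2n+1})$. Solving the
linear steps backwards gives
\begin{equation}\label{e:output}
y_3=sx'/\Lambda+\xi',\qquad y_4=\mu sx'/\Lambda+\xi'/\mu .
\end{equation}

\begin{lemm}\label{l:branches}
Let $|\xi|,|x'|\leq\Lambda/200$. Then~\eqref{e:recurrence} sends $(x,\xi)$ to
$(x',\xi')$ if and only if $(x',\xi')=\kappa_a(x,\xi)$ for some $a\in\mathcal A$.
\end{lemm}

\begin{proof}
Write $y_2=\psi(t)$. The equations~\eqref{e:recurrence} for $j=1,3,2$ become
\begin{gather*}
\psi(y_1)-\psi(t)=(\mu-\mu^{-1})s\xi/\Lambda,\qquad
\psi(y_3)-\psi(t)=(\mu-\mu^{-1})sx'/\Lambda,\\
(y_1-t)+(y_3-t)=\phi(t).
\end{gather*}
The first two give $|y_1-t|,|y_3-t|\leq0.06$, and so $|\phi(t)|\leq0.12$. Hence
$|t-a|\leq0.12$ for some $a$, and $t,y_1,y_3$ lie within $1/4$ of $a$. There the
system is affine, and its unique solution is
$$
t=a+\sigma_a(\xi+x')/\Lambda,\qquad y_1=\gamma_a(x')+s\xi/\Lambda,\qquad
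y_3=\gamma_a(\xi)+sx'/\Lambda .
$$
Conversely, for each $a$ these three numbers lie within $1/4$ of $a$ and thus solve
the system. By~\eqref{e:coordinates} and~\eqref{e:output}, they correspond to
$x=\gamma_a(x')$ and $\xi'=\gamma_a(\xi)$.
\end{proof}

\subsection{Lenses}\label{s:lenses}

We use Abel's integral equation as in the classical inversion of travel times by
Herglotz and Wiechert. Suppose that near a point $(\rho_0,0)$, $\rho_0>0$, a metric
has the form
\begin{equation}\label{e:clairaut}
A_0(\rho)^2d\rho^2+\rho^2d\theta^2,
\end{equation}
and that a reference geodesic is tangent to $\partial_\theta$ at this point. Along
each nearby geodesic, $J=\rho^2\dot\theta$ is constant and equal to the minimum of
$\rho$, and $|d\theta/d\rho|=JA_0/(\rho\sqrt{\rho^2-J^2})$. Replace $A_0$ by
$A_0+b(\rho)$, where $b$ vanishes for $\rho$ slightly above $\rho_0$. Then the
outgoing part of the geodesic is translated in $\theta$ by
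$$
\Theta(J)=2J\int_J^\infty\frac{b(\rho)\,d\rho}{\rho\sqrt{\rho^2-J^2}} .
$$
Any smooth $\Theta$ supported near $\rho_0$ is obtained in this way, from the
smooth function
$$
b(\rho)=-\frac{\rho^2}\pi\int_\rho^\infty
\frac{(\Theta(J)/J)'}{\sqrt{J^2-\rho^2}}\,dJ .
$$

Let $\Theta$ depend on a small parameter $r>0$, be bounded in $C^1$, and be
supported in $|J-\rho_0|\leq Cr$. Then $b=0$ for $\rho\geq\rho_0+Cr$, and
$\sup|b|=\OO(r^{1/2})$ near $\rho_0$. Fix a cutoff $\chi_1(\rho,\theta)$,
independent of $r$, with small support and equal to $1$ near $(\rho_0,0)$. We call
the metric
$$
A^2d\rho^2+\rho^2d\theta^2,\qquad A:=A_0+\chi_1b,
$$
a \emph{lens}. The function $\rho$ has a strict minimum along the reference
geodesic. So for small $r$, geodesics in a fixed small neighborhood of it meet
$\supp(\chi_1b)$ only where $\chi_1\equiv1$, and they are translated by exactly
$\Theta(J)$.

Write unit vectors as
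$\rho^{-1}\cos\vartheta\,\partial_\theta+A^{-1}\sin\vartheta\,\partial_\rho$. The
equations for arbitrary geodesics of the lens are
\begin{equation}\label{e:geodesic}
\dot\rho=\frac{\sin\vartheta}A,\qquad \dot\theta=\frac{\cos\vartheta}\rho,\qquad
\dot\vartheta=\frac{\cos\vartheta-(\partial_\theta A)\sin\vartheta}{A\rho}.
\end{equation}
They do not involve $\partial_\rho A$. Thus, if we identify unit circle bundles by
means of $\vartheta$, the geodesic vector field converges uniformly to the
unperturbed one as $r\to0$.

\subsection{The hyperbolic cylinder}

The isometry $G(\zeta)=\mathsf t-1/\zeta$ of the upper half-plane translates by
$\log s$ along the semicircle from $\mu^{-1}$ to $\mu$. Our cylinder is the
quotient by $G^n$. Let $\zeta_0$ be the point of this semicircle with
$|\zeta_0|=1$, and let $\zeta_1$ be its highest point. Put
$\zeta_{j+2}:=G(\zeta_j)$. The points $\zeta_j$, $j\in\mathbb Z$, are distinct and
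follow each other along the axis.

The metric has the form~\eqref{e:clairaut} near $\zeta_0$ with
$(\rho,\theta)=(|\zeta|/\Im\zeta,\log|\zeta|)$, and near $\zeta_1$ with
$(\rho,\theta)=(1/\Im\zeta,\Re\zeta)$. In both cases the axis is tangent to
$\partial_\theta$. Transporting these coordinates by $G$, we place disjoint lenses
at all $\zeta_j$, periodically in $j$ with period $2n$.

A hyperbolic geodesic near the axis is a semicircle, with center $x_0$ and radius
$R$. Put $u:=-\log R$ and $v:=x_0/R$. The momenta of the dilation and translation
Killing fields are $v$ and $e^u$. Dilations shift $u$ at unit speed, so $(u,v)$
are, up to sign, Darboux coordinates on the space of geodesics. In these
coordinates:
\begin{itemize}
\item the lens at $\zeta_0$ acts by $(u,v)\mapsto(u-\Theta(v),v)$;
\item the lens at $\zeta_1$ acts by $(u,v)\mapsto(u,v+e^u\Theta(e^u))$;
\item $G^{-1}(\zeta)=-1/(\zeta-\mathsf t)$ acts by
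$(u,v)\mapsto(\log(\tilde v^2-1)-u,\tilde v)$, where $\tilde v=\mathsf te^u-v$.
\end{itemize}

Consider a geodesic of the perturbed metric which stays close to the axis. Let
$(u_j,v_j)$ be the coordinates of the image under $G^{-j}$ of its arc between the
lenses at $\zeta_{2j}$ and $\zeta_{2j+1}$. If $\Theta_j$ belongs to the lens at
$\zeta_j$, then
$$
u_j+u_{j-1}=\log(v_j^2-1)-\Theta_{2j}(v_j),\qquad
v_{j+1}+v_j=e^{u_j}\big(\mathsf t-\Theta_{2j+1}(e^{u_j})\big).
$$
The axis has radius $R_*=(\mu-\mu^{-1})/2$ and coordinates $u_*=-\log R_*$,
$v_*=\mathsf t/(2R_*)$. Put $Y_{2j}:=R_*(v_j-v_*)$ and $Y_{2j+1}:=u_j-u_*$. Since
$v_*^2-1=R_*^{-2}$, the two equations become
\begin{equation}\label{e:actual}
Y_{j+1}+Y_{j-1}=F_j^0(Y_j)+f_j(Y_j),\qquad F_j^0(Y)=\mathsf tY+\OO(Y^2).
\end{equation}
Here $F_j^0$ is fixed, and any $f_j$ supported near $0$ is obtained from a suitable
$\Theta_j$. We choose
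$$
f_j(Y):=\chi_2(Y/r)\big(rF_j(Y/r)-F_j^0(Y)\big),
$$
where $\chi_2\in C_0^\infty(\mathbb R;[0,1])$ is equal to $1$ on $[-5q,5q]$. The
$f_j$ are bounded in $C^1$ and supported in $|Y|\leq Cr$, so~\S\ref{s:lenses}
applies. This defines the metric $g$ for small $r$.

\subsection{Proof of Proposition~\ref{l:example}}

Take a transversal to the flow between the lenses at $\zeta_0$ and $\zeta_1$.
Parametrize it by $\iota_+(x,\xi)$, using~\eqref{e:coordinates} with $y_j=Y_j/r$.
Then $\iota_+^*d\boldsymbol\alpha=c\,d\xi\wedge dx$ for a constant $c\neq0$. Let
$\iota_-(x,\xi)$ be the covector opposite to $\iota_+(\xi,x)$. Then
$\iota_-^*d\boldsymbol\alpha=c\,d\xi\wedge dx$ as well.

Let $\mathcal V$ be a small fixed neighborhood of the two closed orbits of the
cylinder. It has two components, and~\eqref{e:actual} describes the trajectories in
one of them. We claim that for small $r$, the set $\mathcal V$ contains every
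trapped trajectory and every segment of a trajectory with both endpoints in
$\Sigma_+\cup\Sigma_-$.

Indeed, these stay over a fixed convex collar containing the lenses. If the claim
fails, then by~\eqref{e:geodesic} and the Arzel\`a--Ascoli theorem we obtain in the
limit $r\to0$ a trajectory of the unperturbed flow, defined on a closed and
possibly infinite interval. It stays over the collar, passes through a point
outside of $\mathcal V$, and each of its finite endpoints lies on a closed orbit.
The two closed orbits are the only trapped trajectories of the cylinder, so this is
impossible. In particular, no trajectory meets both $\Sigma_+$ and $\Sigma_-$.

Consider now a segment with endpoints in $\Sigma_+$, or a trapped trajectory in the
same component of $\mathcal V$. If $\mathcal V$ and $r$ are small, there is
$\mathsf t'>2$ such that along the trajectory
$$
|Y_j|\geq2qr\quad\Longrightarrow\quad|Y_{j+1}+Y_{j-1}|\geq\mathsf t'|Y_j| .
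$$
This holds because the right-hand side of~\eqref{e:actual} is then a convex
combination of $\mathsf tY_j$ and $F_j^0(Y_j)$. At a point of $\Sigma_+$ we have
$|Y_1|\leq5qr$. By the maximum principle, $|Y_j|\leq5qr$ along the whole segment or
trajectory. Hence $y_j=Y_j/r$ solves~\eqref{e:recurrence}.

By~\eqref{e:coordinates} and~\eqref{e:output},
$$
x=\frac{\mu y_1-y_0}{\mu-\mu^{-1}},\qquad \xi'=\frac{\mu y_3-y_4}{\mu-\mu^{-1}} .
$$
So at every crossing of the transversal both coordinates are bounded by
$18q\leq\Lambda/200$. By Lemma~\ref{l:branches}, consecutive crossings are related
by one of the maps $\kappa_a$. It follows that all crossings other than the
endpoints lie in $[-q/2,q/2]^2$. This proves assumption~\eqref{a:section} and the
`only if' part of assumption~\eqref{a:return} for $\Sigma_+$.

Conversely, let $(x,\xi)$ and $\kappa_a(x,\xi)$ lie in $\Omega$. By
Lemma~\ref{l:branches} they are joined by a solution to~\eqref{e:recurrence}, and
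$|y_j|\leq5q$ by the maximum principle. Then $ry_j$ solves~\eqref{e:actual}, so it
describes the trajectory of $\iota_+(x,\xi)$. The return time tends to $\ell$
uniformly as $r\to0$.

The exchange of $x$ and $\xi$ conjugates $\kappa_a$ to $\kappa_a^{-1}$, so the same
statements hold for $\Sigma_-$. Finally,
$\iota_\pm^*\boldsymbol\alpha=c\,\xi\,dx+dt_\pm$ for some functions
$t_\pm=\OO(r)$. Replacing $\iota_\pm$ by $\varphi^{-t_\pm}\circ\iota_\pm$ gives
assumption~\eqref{a:form} and changes the return times by $\OO(r)$. All three
assumptions therefore hold once $r$ is fixed small enough.\qed

\begin{thebibliography}{NSZ14}

\bibitem[DD]{DD} K. Datchev and S. Dyatlov,
\emph{Fractal Weyl laws for asymptotically hyperbolic manifolds},
Geom. Funct. Anal. \textbf{23} (2013), 1145--1206.

\bibitem[Dy15]{Dy} S. Dyatlov,
\emph{Resonance projectors and asymptotics for $r$-normally hyperbolic trapped sets},
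J. Amer. Math. Soc. \textbf{28} (2015), 311--381; arXiv:1301.5633.

\bibitem[Dy19]{Dy19} S. Dyatlov,
\emph{Improved fractal Weyl bounds for hyperbolic manifolds},
with an appendix with D. Borthwick and T. Weich,
J. Eur. Math. Soc. \textbf{21} (2019), 1595--1639.

\bibitem[DJ]{DJ} S. Dyatlov and L. Jin,
\emph{Resonances for open quantum maps and a fractal uncertainty principle},
Comm. Math. Phys. \textbf{354} (2017), 269--316.

\bibitem[FT]{FT} F. Faure and M. Tsujii,
\emph{Prequantum transfer operator for symplectic Anosov diffeomorphism},
Ast\'erisque \textbf{375} (2015).

\bibitem[GeSj]{GS} C. G\'erard and J. Sj\"ostrand,
\emph{Semiclassical resonances generated by a closed trajectory of hyperbolic type},
Comm. Math. Phys. \textbf{108} (1987), 391--421.

\bibitem[GoSi]{GoSi} I. C. Gohberg and E. I. Sigal,
\emph{An operator generalization of the logarithmic residue theorem and Rouch\'e's theorem},
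Mat. Sb. \textbf{84} (1971), 607--629.

\bibitem[GLZ]{GLZ} L. Guillop\'e, K. Lin, and M. Zworski,
\emph{The Selberg zeta function for convex co-compact Schottky groups},
Comm. Math. Phys. \textbf{245} (2004), 149--176.

\bibitem[GZ]{GZ} L. Guillop\'e and M. Zworski,
\emph{The wave trace for Riemann surfaces},
Geom. Funct. Anal. \textbf{9} (1999), 1156--1168.

\bibitem[H\"o]{Ho} L. H\"ormander,
\emph{The Analysis of Linear Partial Differential Operators IV}, Springer, 1985.

\bibitem[JN10]{JN10} D. Jakobson and F. Naud,
\emph{Lower bounds for resonances of infinite-area Riemann surfaces},
Anal. PDE \textbf{3} (2010), 207--225.

\bibitem[JN12]{JN12} D. Jakobson and F. Naud,
\emph{On the critical line of convex co-compact hyperbolic surfaces},
Geom. Funct. Anal. \textbf{22} (2012), 352--368.

\bibitem[JP]{JP} P. Jorgensen and S. Pedersen,
\emph{Dense analytic subspaces in fractal $L^2$-spaces},
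J. Anal. Math. \textbf{75} (1998), 185--228.

\bibitem[LSZ]{LSZ} W. Lu, S. Sridhar, and M. Zworski,
\emph{Fractal Weyl laws for chaotic open systems},
Phys. Rev. Lett. \textbf{91} (2003), 154101.

\bibitem[Na]{Na} F. Naud,
\emph{Density and location of resonances for convex co-compact hyperbolic surfaces},
Invent. Math. \textbf{195} (2014), 723--750.

\bibitem[No]{No} S. Nonnenmacher,
\emph{Spectral problems in open quantum chaos},
Nonlinearity \textbf{24} (2011), R123--R167.

\bibitem[NSZ11]{NSZ11} S. Nonnenmacher, J. Sj\"ostrand, and M. Zworski,
\emph{From open quantum systems to open quantum maps},
Comm. Math. Phys. \textbf{304} (2011), 1--48.

\bibitem[NSZ14]{NSZ14} S. Nonnenmacher, J. Sj\"ostrand, and M. Zworski,
\emph{Fractal Weyl law for open quantum chaotic maps},
Ann. of Math. \textbf{179} (2014), 179--251.

\bibitem[NZ]{NZ} S. Nonnenmacher and M. Zworski,
\emph{Distribution of resonances for open quantum maps},
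Comm. Math. Phys. \textbf{269} (2007), 311--365.

\bibitem[Sj]{Sj} J. Sj\"ostrand,
\emph{Geometric bounds on the density of resonances for semiclassical problems},
Duke Math. J. \textbf{60} (1990), 1--57.

\bibitem[SZ02]{SZ02} J. Sj\"ostrand and M. Zworski,
\emph{Quantum monodromy and semi-classical trace formulae},
J. Math. Pures Appl. \textbf{81} (2002), 1--33.

\bibitem[SZ07]{SZ07} J. Sj\"ostrand and M. Zworski,
\emph{Fractal upper bounds on the density of semiclassical resonances},
Duke Math. J. \textbf{137} (2007), 381--459.

\bibitem[Ti]{Ti} E. C. Titchmarsh,
\emph{The Theory of the Riemann Zeta-Function}, second edition,
Oxford University Press, 1986.

\bibitem[Va]{Va} A. Vasy,
\emph{Microlocal analysis of asymptotically hyperbolic spaces and high-energy resolvent estimates},
in Inverse Problems and Applications: Inside Out II,
MSRI Publ. \textbf{60}, Cambridge University Press, 2013.

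\bibitem[Zw99]{Zw99} M. Zworski,
\emph{Dimension of the limit set and the density of resonances for convex co-compact hyperbolic surfaces},
Invent. Math. \textbf{136} (1999), 353--409.

\bibitem[Zw12]{Zw12} M. Zworski,
\emph{Semiclassical Analysis}, Graduate Studies in Mathematics \textbf{138}, AMS, 2012.

\bibitem[Zw17]{Zw17} M. Zworski,
\emph{Mathematical study of scattering resonances},
Bull. Math. Sci. \textbf{7} (2017), 1--85.

\end{thebibliography}

\end{document}
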